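\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Orbital stability of the vortex line]{Orbital stability of the straight vortex line\\ in the three-dimensional Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The straight vortex line of the Gross--Pitaevskii equation on $\R^3$ has infinite energy, and it can be bent by a large amount at a small cost. We prove that it is orbitally stable. Every datum of finite renormalized energy, small or not, generates a global solution which remains a standard vortex around a graph, up to an error controlled by the energy. In time $t$ the filament moves by at most $O((t/\log t)^{1/4})$, and this bound is optimal. The proof rests on a global version of the planar coercivity estimate of Gravejat, Pacherie and Smets, and on a momentum balance which also shows that long Kelvin waves obey the linear Schr\"odinger equation.
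\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivations}

Quantized vortex lines carry the rotation of superfluid helium and of atomic condensates. The simplest one is the straight line of unit circulation. Pitaevskii \cite{Pit} described it as a stationary solution of
\begin{equation}\label{GP}
i\partial_t\psi+\Delta\psi+(1-|\psi|^2)\psi=0,\qquad (x,z)\in\R^2\times\R .
\end{equation}
He also found that its long bending modes, the Kelvin waves, have frequency $k^2\log(1/|k|)$.

Much is known about the planar cross-section of this solution. It is minimizing \cite{Mir} and nondegenerate \cite{dPFK}. Gravejat, Pacherie and Smets \cite{GPS} proved a local nonlinear coercivity estimate for its renormalized energy and deduced orbital stability for the planar flow. The linearized planar flow is studied in \cite{CGP,LSS}.

In three dimensions, the rigorous results on filament motion concern prepared data, vanishing core size and bounded intervals of a rescaled time. See Jerrard \cite{Jer02}, Jerrard and Smets \cite{JS} for nearly parallel filaments, and del Pino, Juneman, Musso and Wei \cite{dPJMW} for general closed filaments. The last paper points out that the long-time dynamics for general data remain open. To our knowledge, nonlinear stability of the straight line in $\R^3$ has not been proved, even for smooth compactly supported perturbations.

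Two features separate this problem from the planar one. A small three-dimensional energy does not make every cross-section close to a vortex. Moreover, the Kelvin spectrum has no gap, so the energy does not keep the filament near any fixed line. We prove stability modulo an unknown curve and determine how fast this curve can move.

\subsection{Main results}

Let $(r,\vartheta)$ be polar coordinates for $x$, let $x^\perp=(-x_2,x_1)$, and let $\langle a,b\rangle={\rm Re}(a\bar b)$. The vortex is the solution $V(x)=\rho(r)e^{i\vartheta}$ of $\Delta V+(1-|V|^2)V=0$ whose profile $\rho$ increases from $0$ to $1$. Put
$$
A=\langle iV,\nabla V\rangle=\rho^2x^\perp/r^2,\qquad \nabla_A=\nabla-iA.
$$
Let $H$ be the space of $u\in H^1_{\rm loc}(\R^2,\mathbb C)$ with finite norm
$$
\|u\|_H^2=\int_{\R^2}\left[|\nabla_Au|^2+(1+r)^{-3}|u|^2\right]dx .
$$
The planar energy space of \cite{GPS} is $\cE_2=\{\Psi\in H:\ 1-|\Psi|^2\in L^2\}$. It carries the nonnegative renormalized energy
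$$
E_2(\Psi)=\lim_{R\to\infty}\int_{B_R}[e(\Psi)-e(V)]\,dx,\qquad e(\Psi)=\tfrac12|\nabla\Psi|^2+\tfrac14(1-|\Psi|^2)^2 .
$$
The distance to the vortex with center $a$ and phase $\alpha$, and the distance to the orbit of $V$, are defined by
$$
\delta_{a,\alpha}(\Psi)^2=\|e^{-i\alpha}\Psi(\cdot+a)-V\|_H^2+\big\||\Psi(\cdot+a)|^2-|V|^2\big\|_{L^2}^2,\qquad D(\Psi)=\inf_{a,\alpha}\delta_{a,\alpha}(\Psi).
$$

For a function $\psi$ on $\R^3$ we write $\psi^z=\psi(\cdot,z)$. The energy space $\cE$ of the vortex line consists of all $\psi\in H^1_{\rm loc}(\R^3)$ such that $\psi^z\in\cE_2$ for a.e.\ $z$ and
\begin{equation}\label{energy}
E(\psi)=\int_\R E_2(\psi^z)\,dz+\frac12\int_{\R^3}|\partial_z\psi|^2\,dx\,dz<\infty .
\end{equation}
It contains $V+H^1(\R^3)$, and $E(V+w)\le C(\|w\|_{H^1}^2+\|w\|_{H^1}^4)$ by Lemma \ref{lem-expansion} below. Our main result is the following.

\begin{theorem}\label{th-stability}
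For every $\psi_0\in\cE$, equation \eqref{GP} has a unique solution $\psi\in\psi_0+C(\R,H^1(\R^3))$ with $\psi(0)=\psi_0$. It takes values in $\cE$ and conserves $E$.

For every $M>0$ there is $C_M$ with the following property. If $\eps>0$ and $E(\psi_0)\le\eps^2\le M$, then there are a constant $\theta_\infty$ and, for each $t\in\R$, Lipschitz maps $\gamma(t,\cdot):\R\to\R^2$ and $\theta(t,\cdot):\R\to\R$ such that
\begin{gather}
\int_\R\left[\delta_{\gamma(t,z),\theta(t,z)}(\psi(t)^z)^2+|\partial_z\gamma|^2+|\partial_z\theta|^2\right]dz+\|\partial_z\psi(t)\|^2_{L^2}\le C_M\eps^2,\label{main-bound}\\
\|\partial_z\gamma(t,\cdot)\|_{L^\infty}+\|e^{i\theta(t,\cdot)}-e^{i\theta_\infty}\|_{L^\infty}\le C_M\eps .\label{main-sup}
\end{gather}
In particular, for all $t,z_0\in\R$ and $R>0$,
\begin{equation}\label{main-local}
\big\|\psi(t)-e^{i\theta_\infty}V(\cdot-\gamma(t,z_0))\big\|_{H^1(B_R(\gamma(t,z_0))\times(z_0-R,z_0+R))}\le C_{M,R}\,\eps .
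\end{equation}
\end{theorem}

Thus only the position of the filament has to be modulated in \eqref{main-local}. By Lemma \ref{lem-parameters} below, these bounds determine $\gamma$ up to a uniform error $O(\eps)$. The next theorem describes its motion. We identify $\R^2$ with $\mathbb C$ and set $\ell(s)=(3+|s|)/\log(3+|s|)$.

\begin{theorem}\label{th-drift}
The curves in Theorem \ref{th-stability} have the following properties.

{\rm(i)} For all $t,t',z,z'\in\R$,
\begin{equation}\label{modulus}
|\gamma(t,z)-\gamma(t',z')|\le C_M\,\eps\left[\ell(z-z')^{1/2}+\ell(t-t')^{1/4}\right].
\end{equation}

{\rm(ii)} Let $\psi_n$ be solutions with $E(\psi_n)\le M$ and curves $\gamma_n$, and let $\lambda_n\to\infty$. Then a subsequence of
$$
\Gamma_n(t,z)=\Big(\frac{\log\lambda_n}{\lambda_n}\Big)^{1/2}\Big[\gamma_n\Big(\frac{\lambda_n^2\,t}{\log\lambda_n},\lambda_nz\Big)-\gamma_n(0,0)\Big]
$$
converges locally uniformly to a continuous distributional solution of $i\partial_t\Gamma+\partial_z^2\Gamma=0$.

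{\rm(iii)} There is $c>0$ such that, for each $\eps\in(0,1]$ and all sufficiently large $T$, some $\psi_0\in V+C_c^\infty(\R^3)$ with $E(\psi_0)\le\eps^2$ satisfies
$$
|\gamma(T,0)-\gamma(0,0)|\ge c\,\eps\,(T/\log T)^{1/4}.
$$
\end{theorem}

Both theorems rely on a planar inequality. Its lower bound was proved in \cite{GPS} when $D(\Psi)$ is small.

\begin{theorem}\label{th-planar}
There is $C>0$ such that $C^{-1}D(\Psi)^2\le E_2(\Psi)\le CD(\Psi)^2$ for all $\Psi\in\cE_2$.
\end{theorem}

Consequently $E(\psi)$ is comparable, with absolute constants, to $\int D(\psi^z)^2dz+\|\partial_z\psi\|_{L^2}^2$. We make no claim of asymptotic stability. The data in Theorem \ref{th-drift}(iii) are small in energy but not in $H^1(\R^3)$, and we do not know whether the filament can drift far when $\psi_0-V$ is small in $H^1$.

\subsection{Methodology and organization of the paper}

As in \cite{GS}, we treat the density variation $\eta=|\Psi|^2-|V|^2$ as a separate variable. We also expand the energy differently in the core and in the far field, as is done for the planar vortex in \cite{GPS} and for kinks in \cite{HKP}.

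To remove the smallness assumption of \cite{GPS}, we regularize $\Psi$ in the manner of Almeida and Bethuel \cite{AB} and apply the ball growth method of Jerrard \cite{Jer99} and Sandier \cite{San}. This produces a center around which the degree equals one, except on a set of radii whose logarithmic measure is at most linear in the energy. Theorem \ref{th-planar} is proved in this way in Section \ref{sec-2}. Section \ref{sec-3} joins the centers of the cross-sections into a curve and proves Theorem \ref{th-stability}.

In Section \ref{sec-4} we test the momentum equation with divergence-free fields, as in \cite{Jer02,JS}. All errors are bounded through \eqref{main-bound}, so no preparation of the data is needed. Appendix \ref{app} treats the Cauchy problem, extending the planar approach of \cite{BS,GPS}.

The sliced energy \eqref{energy} and the logarithmic growth of the translation modes also appear in the classification of entire minimizers by Liu and Zhao \cite{LZ}. That paper contains a compactness statement for almost minimizing planar maps which is close to Step 2 of Section \ref{sec-2-4}.

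\section{Proof of the global coercivity in the plane}\label{sec-2}

In this section $\lesssim$ hides absolute constants, and $S_r(a)=\partial B_r(a)$.

\subsection{Expansion of the energy}

The vortex is smooth and odd, $\rho'(0)>0$, and
$$
1-\rho^2=r^{-2}+O(r^{-4}),\qquad\rho'=O(r^{-3}),\qquad\rho''=O(r^{-4})
$$
as $r\to\infty$; see \cite{HH} and \cite[Lemma A.1]{GPS}. Hence, at infinity,
\begin{gather*}
|A|+|\nabla V|=O(r^{-1}),\qquad|\nabla A|+|\nabla^2V|=O(r^{-2}),\\
|\nabla_AV|+|A-\nabla\vartheta|=O(r^{-3}),\qquad{\rm curl}\,A=O(r^{-4}),\qquad e(V)=\tfrac1{2r^2}+O(r^{-4}).
\end{gather*}
Also ${\rm curl}\,A$ is radial, with integral $2\pi$.

We use the planar Hardy inequality
$$
\int\frac{|f|^2\,dx}{(1+r)^2\log^2(2+r)}\lesssim\|\nabla f\|_{L^2}^2+\|f\|^2_{L^2(B_2)}.
$$
Applied to $f=|u|$, it gives for $\lambda\ge2$
\begin{equation}\label{hardy}
\lambda^{-1}\|u\|_{L^2(B_{3\lambda})}+\|\nabla u\|_{L^2(B_{3\lambda})}\lesssim\log\lambda\,\|u\|_H .
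\end{equation}
It also gives, for each fixed $R\ge1$, the equivalence
\begin{equation}\label{equiv}
\|u\|_H^2\asymp\|u\|^2_{H^1(B_R)}+\|\nabla(ue^{-i\vartheta})\|^2_{L^2(r>R)}.
\end{equation}

The squared norm used in \cite{GPS} is $\int[|\nabla(u\bar V)|^2+(1-\rho^2)|\nabla u|^2]$. It controls $u\nabla\bar V$, and hence $u$, in $L^2(B_2)$. By Hardy's inequality for $u\bar V$ it controls the weighted term in $\|u\|_H^2$. The identity $\nabla(u\bar V)=\bar V\nabla_Au+u\overline{\nabla_AV}$ then shows that the two norms are equivalent. We may therefore quote the following.

\begin{proposition}[{\cite[Propositions 1, 2 and Theorem 1]{GPS}}]\label{prop-GPS}
The limit $E_2$ exists on $\cE_2$. Both $\cE_2$ and $E_2$ are invariant under translations and constant phase shifts. One has $E_2\ge0$, with equality exactly on the orbit of $V$. There are $\kappa,\delta_0>0$ such that $E_2(\Psi)\ge\kappa D(\Psi)^2$ whenever $D(\Psi)<\delta_0$.
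\end{proposition}

The first formula below is a form of the decomposition in \cite{GPS}.

\begin{lemma}\label{lem-expansion}
There is a bounded quadratic form $Q$ on $H$ such that, for $V+u\in\cE_2$,
\begin{equation}\label{expansion}
E_2(V+u)=\tfrac12Q(u)+\tfrac14\|\eta\|_{L^2}^2,\qquad\eta=|V+u|^2-|V|^2 .
\end{equation}
In particular, $E_2\lesssim D^2$. If $\Psi,\tilde\Psi\in\cE_2$ and $\Psi-\tilde\Psi\in L^2$, then for all $(a,\alpha)$
\begin{equation}\label{comparison}
\delta_{a,\alpha}(\Psi)^2\lesssim E_2(\Psi)+\delta_{a,\alpha}(\tilde\Psi)^2+\|\Psi-\tilde\Psi\|_{L^2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Expand the energy on $B_R$ and use the equation for $V$. The boundary term is $O(R^{-3}\int_{S_R}|u|)$. It is integrable in $R$, so it tends to zero along a sequence. This gives \eqref{expansion} with
$$
Q(u)=\lim_{R\to\infty}\int_{B_R}\left[|\nabla u|^2-(1-\rho^2)|u|^2\right]dx,
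$$
provided the limit exists. For $r>1$ put $v=ue^{-i\vartheta}$. The integrand equals
$$
|\nabla v|^2+O(r^{-4})|v|^2+2r^{-1}\langle iv,\partial_\tau v\rangle ,
$$
where $\partial_\tau$ is the unit tangential derivative. Subtracting the mean of $v$ on $S_r$ and using Wirtinger's inequality, we get $|\int_{S_r}\langle iv,\partial_\tau v\rangle|\le r\int_{S_r}|\partial_\tau v|^2$. By \eqref{equiv}, the limit exists and $Q$ is bounded.

For \eqref{comparison} we may take $(a,\alpha)=(0,0)$. Put $\tilde u=\tilde\Psi-V$ and $h=\Psi-\tilde\Psi$. Then $h\in H\cap L^2=H^1$ and $Q(h)\ge\|h\|_{H^1}^2-2\|h\|_{L^2}^2$. Hence
$$
2E_2(\Psi)\ge\|h\|_{H^1}^2+\tfrac12\|\eta\|^2_{L^2}-2\|h\|_{L^2}^2-C\|\tilde u\|_H\|h\|_{H^1}-C\|\tilde u\|_H^2,
$$
and Young's inequality concludes the proof.
\end{proof}

\begin{lemma}\label{lem-parameters}
Let $\Psi\in\cE_2$ and $\sigma=|a-a'|+|e^{i\alpha}-e^{i\alpha'}|$.

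{\rm(a)} If $|a-a'|\le L$, then $\delta_{a',\alpha'}(\Psi)\le C_L(\delta_{a,\alpha}(\Psi)+\sigma)$.

{\rm(b)} If $\delta_{a,\alpha}(\Psi)+\delta_{a',\alpha'}(\Psi)\le\Lambda$, then $\sigma\le C_\Lambda(\delta_{a,\alpha}(\Psi)+\delta_{a',\alpha'}(\Psi))$.
\end{lemma}

\begin{proof}
Take $(a,\alpha)=(0,0)$. The decay of $\nabla A$ shows that translations by $|a'|\le L$ are uniformly bounded on $H$. Since $V,\partial_1V,\partial_2V\in H$ and $\nabla|V|^2\in L^2$, part (a) follows.

For (b), put $G=A-A(\cdot-a')$. Subtracting the two covariant derivatives of $\Psi$ gives $\|G\Psi\|_{L^2}\lesssim1+\Lambda$. Since $A\in L^4$ and $\|1-|\Psi|^2\|_{L^2}\lesssim1+\Lambda$, we get $\|G\|_{L^2}\lesssim1+\Lambda$. As $A\notin L^2$, Fatou's lemma yields $|a'|\le L$ for some $L=L(\Lambda)$. Thus
$$
\|V-e^{i\alpha'}V(\cdot-a')\|_{L^2(B_{L+1})}\le C_\Lambda(\delta_{0,0}(\Psi)+\delta_{a',\alpha'}(\Psi)).
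$$
The map $(a',e^{i\alpha'})\mapsto e^{i\alpha'}V(\cdot-a')\in L^2(B_{L+1})$ is injective on $\bar B_L\times\mathbb S^1$, because $V$ has exactly one zero. It is an immersion, because $\partial_1V,\partial_2V,iV$ are linearly independent over $\R$ near that zero. By compactness it is bi-Lipschitz, which proves (b).
\end{proof}

\subsection{Regularization}

The next lemma is used in dimensions two and three. Put $\cN(\phi)=\Delta\phi+(1-|\phi|^2)\phi$ and
$$
q_\phi(w)=\int\left[\tfrac12|\nabla w|^2-\tfrac12(1-|\phi|^2)|w|^2+\tfrac14(|\phi+w|^2-|\phi|^2)^2\right].
$$
We denote the real pairing of $H^{-1}$ and $H^1$ by $(\cdot,\cdot)$.

\begin{lemma}\label{lem-regular}
Let $n\in\{2,3\}$ and $\psi\in H^1_{\rm loc}(\R^n)\cap(L^\infty+L^4)$. Let $F:\psi+H^1\to[0,\infty]$ be lower semicontinuous for the $H^1$ distance, with $F(\psi)<\infty$. Assume that $F(\phi+w)=F(\phi)+\int[e(\phi+w)-e(\phi)]$ for $\phi\in\psi+H^1$ and $w\in C_c^\infty$. Then $F$ is finite, $\cN(\phi)\in H^{-1}$, and
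\begin{equation}\label{increment}
F(\phi+w)=F(\phi)-(\cN(\phi),w)+q_\phi(w),\qquad\phi\in\psi+H^1,\quad w\in H^1 .
\end{equation}
Moreover, there is $w\in H^1$ such that $\Phi=\psi+w$ satisfies $\cN(\Phi)=2w$ and
\begin{equation}\label{regular}
F(\Phi)+\|w\|_{L^2}^2+\tfrac12\|w\|_{H^1}^2+\tfrac14\big\||\Phi|^2-|\psi|^2\big\|_{L^2}^2\le F(\psi).
\end{equation}
\end{lemma}

\begin{proof}
Since $H^1\subset L^2\cap L^4$, the function $q_\phi$ is continuous and bounded on bounded subsets of $H^1$. Likewise, $w\mapsto\cN(\phi+w)-\cN(\phi)$ is continuous from $H^1$ to $H^{-1}$.

If $F(\phi)<\infty$, then \eqref{increment} holds for $w\in C_c^\infty$. As $F\ge0$, we obtain $(\cN(\phi),w)\le F(\phi)+q_\phi(w)$, so $\cN(\phi)\in H^{-1}$. Lower semicontinuity gives the inequality $\le$ in \eqref{increment} for all $w\in H^1$; in particular $F$ is finite. The increments on the right of \eqref{increment} for $(\phi,w)$ and for $(\phi+w,-w)$ add up to zero if $w\in C_c^\infty$, and hence for all $w\in H^1$. Applying the inequality to both pairs gives equality.

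By \eqref{increment}, the functional $w\mapsto F(\psi+w)+\|w\|_{L^2}^2$ is coercive and weakly lower semicontinuous on $H^1$. A minimizer satisfies $\cN(\Phi)=2w$. Then $F(\psi)=F(\Phi)+2\|w\|_{L^2}^2+q_\Phi(-w)$, which implies \eqref{regular}.
\end{proof}

If $\Psi\in\cE_2$, then $\Psi\in L^\infty+L^4$, and $E_2$ is continuous on $\Psi+H^1$ by \eqref{expansion}. So the lemma applies to $F=E_2$.

\subsection{Location of the vortex}

Let $\Phi\in H^2_{\rm loc}(\R^2)$, $f=|\Phi|$ and $\mu=1-f^2$. Let $S$ be a circle of radius $r\ge24$, and let $\vartheta$ be the angle about its center. Suppose that $f\ge1/2$ on $S$ and that $\Phi$ has degree $k$ there, so that $\Phi=fe^{i(k\vartheta+\omega)}$ on $S$ with $\omega$ periodic. If $|k|\le3$, then
\begin{equation}\label{circle-good}
\int_S\left[\tfrac12|\nabla\Phi|^2+\tfrac18\mu^2\right]\ge\frac{\pi k^2}{r}+\frac14\int_S|\nabla(\Phi e^{-ik\vartheta})|^2-\frac{C_1}{r^3}.
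\end{equation}
Indeed,
$$
\tfrac12f^2\Big(\frac kr+\partial_\tau\omega\Big)^2=\frac{k^2}{2r^2}+\frac kr\partial_\tau\omega+\tfrac12f^2(\partial_\tau\omega)^2-\frac{\mu k^2}{2r^2}-\frac{\mu k}{r}\partial_\tau\omega .
$$
The second term integrates to zero. The last two are bounded in modulus by $\mu^2/16+81r^{-4}$ and by $\frac14f^2(\partial_\tau\omega)^2+36\mu^2r^{-2}$. This proves \eqref{circle-good}.

If $|k|\ge4$, the Cauchy--Schwarz inequality gives $\frac12\int_S|\nabla\Phi|^2\ge\pi k^2/(4r)\ge\pi|k|/r$. Thus for every $k$
\begin{equation}\label{circle-degree}
\int_S\left[\tfrac12|\nabla\Phi|^2+\tfrac18\mu^2\right]\ge\frac{\pi|k|}{r}-\frac{C_1}{r^3}.
\end{equation}
Finally, with no assumption on $f$, we have $|\nabla\Phi|^2\ge\frac12|\nabla(\Phi e^{-i\vartheta})|^2-f^2r^{-2}$ and $f^2\le2+\mu^2/4$. Hence
\begin{equation}\label{circle-bad}
\int_S\left[\tfrac12|\nabla\Phi|^2+\tfrac18\mu^2\right]\ge\frac14\int_S|\nabla(\Phi e^{-i\vartheta})|^2-\frac{2\pi}{r}.
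\end{equation}

\begin{proposition}\label{prop-center}
Let $\Phi\in\cE_2$ satisfy $\cN(\Phi)=2w$ and $E_2(\Phi)+\|w\|_{L^2}^2\le m$. Then there are $a\in\R^2$, $L\ge24$ with $\log L\lesssim1+m$, and a set $\mathcal B\subset(L,\infty)$ of measure at most $2L$ with the following property. For $r\in(L,\infty)\setminus\mathcal B$, we have $|\Phi|>1/2$ on $S_r(a)$, and $\Phi$ has degree one on this circle.
\end{proposition}

\begin{proof}
Elliptic regularity gives $\Phi\in H^2_{\rm loc}$. Put $U=\int\mu^2$ and $K=\{|\Phi|\le1/2\}$.

If $\int_{B_1(y)}(|w|^2+\mu^2)\le1$, then $\Phi$ is bounded in $L^4(B_1(y))$ and $\Delta\Phi=2w-\mu\Phi$ is bounded in $L^{4/3}(B_1(y))$. Hence $\Phi$ is bounded in $C^{0,1/2}(B_{1/2}(y))$ by an absolute constant. It follows that $\int_{B_1(y)}(|w|^2+\mu^2)\gtrsim1$ for every $y\in K$. A maximal $2$-separated subset of $K$ therefore has $N\le C_2(m+U)$ points, and $K$ is compact.

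Since $\nabla(\Phi e^{-i\vartheta})\in L^2(r>1)$, there are arbitrarily large circles on which $r\int_{S_r}|\partial_\tau(\Phi e^{-i\vartheta})|^2$ is small. On them $\Phi e^{-i\vartheta}$ has degree zero. So $\Phi$ has degree one at infinity, and $N\ge1$.

Fix an absolute $R_0\ge24$ with $C_1C_2/(2R_0^2)\le1/16$. Cover $K$ by the $N$ discs of radius $R_0$ centered at the chosen points. Whenever two closed discs meet, replace them by one disc which contains both and whose radius is the sum of their radii. Once the discs are disjoint, dilate them about their centers at the exponential rate $e^s$, and merge again whenever two of them touch.

At time $s\ge0$ there are at most $N$ disjoint discs. Each has radius at least $R_0e^s$, and their radii add up to $NR_0e^s$. The annuli swept out during the dilations are disjoint and avoid $K$. The degrees $k_B$ of $\Phi$ on the boundaries of the discs add up to one. Thus $\sum_B|k_B|$ is odd and nonincreasing in $s$. Let $s_0$ be the first time at which it equals one.

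For large $s$ there is a single disc $B(s)$, with a fixed center. Integration of \eqref{circle-degree} over the annuli gives
$$
\int_{B(s)}e(\Phi)\ge\frac18\int_{B(s)}\mu^2+\pi(s+2s_0)-\frac{C_1N}{2R_0^2}.
$$
By translation invariance of $E_2$, the left side equals $\pi\log(NR_0e^s)+E_2(\Phi)+O(1)$ for large $s$, with an absolute bound on the $O(1)$ term. Letting $s\to\infty$, we find
$$
\frac U{16}+2\pi s_0\le C+2m+\pi\log\big(C_2(m+U)\big).
$$
Hence $U+s_0\lesssim1+m$, and $L=NR_0e^{s_0}$ satisfies $\log L\lesssim1+m$.

At time $s_0$ one disc has degree one and all others have degree zero. Let $a$ be the center of that disc, and let $\mathcal B$ be the set of $r>L$ for which $S_r(a)$ meets one of the discs. These choices have the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{th-planar}}\label{sec-2-4}

The upper bound is in Lemma \ref{lem-expansion}. Let $\Psi\in\cE_2$ and $m=E_2(\Psi)$, and let $\Phi=\Psi+w$ be given by Lemma \ref{lem-regular}. By \eqref{regular}, $|D(\Psi)-D(\Phi)|\lesssim\sqrt m$.

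Translate so that $a=0$ in Proposition \ref{prop-center}, and put $W=\Phi e^{-i\vartheta}$. We use \eqref{circle-good} with $k=1$ for $r\in(L,\infty)\setminus\mathcal B$, and \eqref{circle-bad} for the other radii. For $R\ge24$ this gives
\begin{multline}\label{key}
E_2(\Phi)\ge\int_{B_R}[e(\Phi)-e(V)]+\frac18\int_{r>R}\left(|\nabla W|^2+\mu^2\right)\\
-\frac C{R^2}-3\pi\Big(\log_+\frac LR+\frac{2L}{\max(L,R)}\Big).
\end{multline}

\emph{Step 1: large energies.} Taking $R=24$ and using \eqref{equiv}, we obtain $\delta_{0,0}(\Phi)^2\lesssim1+m$. Therefore
\begin{equation}\label{large}
D(\Psi)^2\lesssim1+E_2(\Psi).
\end{equation}

\emph{Step 2: small energies.} We claim that $E_2(\Psi_n)\to0$ implies $D(\Psi_n)\to0$. The translated regularizations $\Phi_n$ have bounded $\delta_{0,0}(\Phi_n)$ and bounded $L_n$. By their equation they are bounded in $H^2_{\rm loc}$. Every subsequence thus has a further subsequence which converges in $H^1_{\rm loc}$ to some $\Phi\in\cE_2$. Letting $n\to\infty$ and then $R\to\infty$ in \eqref{key}, we get
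$$
0\ge E_2(\Phi)+\frac18\lim_{R\to\infty}\limsup_{n\to\infty}\int_{r>R}\left(|\nabla W_n|^2+\mu_n^2\right).
$$
Both terms are nonnegative, so both vanish. By Proposition \ref{prop-GPS}, $\Phi$ lies on the orbit of $V$. By \eqref{equiv}, $\Phi_n\to\Phi$ in $H$ and $|\Phi_n|^2-|\Phi|^2\to0$ in $L^2$. Since translations are bounded on $H$, this gives $D(\Phi_n)\to0$, and the claim follows.

By Step 2 there is $m_0>0$ such that $E_2(\Psi)<m_0$ implies $D(\Psi)<\delta_0$. For such $\Psi$ we apply Proposition \ref{prop-GPS}. For $E_2(\Psi)\ge m_0$ we apply \eqref{large}. \qed

\section{Proof of the orbital stability of the vortex line}\label{sec-3}

In Sections \ref{sec-3} and \ref{sec-4}, implicit constants may depend on $M$ and on fixed test functions. We fix a smooth radial $0\le\chi\le1$, equal to one on $B_1$ and supported in $B_2$, and put $\chi_\lambda(x)=\chi(x/\lambda)$. Given $\gamma$ and $\theta$, we write
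\begin{equation}\label{decomposition}
\psi(x+\gamma(z),z)=e^{i\theta(z)}\big(V(x)+u(x,z)\big),\qquad d(z)=\delta_{\gamma(z),\theta(z)}(\psi^z),
\end{equation}
and $\eta=|V+u|^2-|V|^2$. Thus $d(z)^2=\|u^z\|_H^2+\|\eta^z\|_{L^2}^2$.

\subsection{Decomposition near the vortex line}

\begin{proposition}\label{prop-curve}
Let $\psi\in\cE$ and $E(\psi)\le\eps^2\le M$. There are Lipschitz maps $\gamma,\theta$ with
\begin{equation}\label{curve}
\|d\|_{L^2(\R)}+\|\gamma'\|_{L^2\cap L^\infty}+\|\theta'\|_{L^2\cap L^\infty}\lesssim\eps .
\end{equation}
There is also a constant $\theta_\infty$ such that, for every interval $I$ of length $\lambda\ge2$,
\begin{equation}\label{phase}
\|e^{i\theta}-e^{i\theta_\infty}\|_{L^2(I)}\lesssim\eps\log\lambda,\qquad\|e^{i\theta}-e^{i\theta_\infty}\|_{L^\infty(\R)}\lesssim\eps .
\end{equation}
\end{proposition}

\begin{proof}
Put $g(z)=E_2(\psi^z)+\|\partial_z\psi(\cdot,z)\|_{L^2}^2$ and $g_k=\int_k^{k+2}g$ for $k\in\mathbb Z$. Then $\sum g_k\le4\eps^2$. For $z<z'$ in a set of full measure, $\psi^z,\psi^{z'}\in\cE_2$ and
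$$
\|\psi^z-\psi^{z'}\|_{L^2}^2\le(z'-z)\int_z^{z'}g .
$$
Choose $z_k\in(k,k+1)$ in this set with $E_2(\psi^{z_k})\le\int_k^{k+1}g$. By Theorem \ref{th-planar} (or Proposition \ref{prop-GPS} if the integral vanishes), there are $(a_k,\alpha_k)$ with $\delta_{a_k,\alpha_k}(\psi^{z_k})^2\lesssim\int_k^{k+1}g$. By \eqref{comparison},
\begin{equation}\label{slab}
\delta_{a_k,\alpha_k}(\psi^z)^2\lesssim E_2(\psi^z)+g_k
\end{equation}
for a.e.\ $z\in(k,k+2)$, including $z=z_{k+1}$.

Choose the real numbers $\alpha_k$ so that $|\alpha_{k+1}-\alpha_k|\le\pi$. Lemma \ref{lem-parameters}(b) on the slice $z_{k+1}$ gives $|a_{k+1}-a_k|+|\alpha_{k+1}-\alpha_k|\lesssim\sqrt{g_k}$. Let $(\gamma,\theta)$ be piecewise linear, with value $(a_k,\alpha_k)$ at $z=k$. Lemma \ref{lem-parameters}(a) and \eqref{slab} give $d(z)^2\lesssim E_2(\psi^z)+g_k$ on $(k,k+1)$. This proves \eqref{curve}.

To prove \eqref{phase}, consider the averaged phase
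$$
c(z)=\Big(\int|V|^2\chi_\lambda\,dx\Big)^{-1}\int\psi(x+\gamma(z),z)\,\bar V\chi_\lambda\,dx .
$$
By \eqref{hardy}, $|c-e^{i\theta}|\lesssim d\log\lambda$. By parity, $\int\bar V\chi_\lambda\nabla V=0$. Differentiating and using \eqref{hardy} again, we get
$$
|c'(z)|\lesssim\lambda^{-1}\left(\|\partial_z\psi(\cdot,z)\|_{L^2}+|\gamma'(z)|\,d(z)\log\lambda\right).
$$
So the oscillation of $c$ on $I$ is $O(\eps\lambda^{-1/2})$. If $m_I$ denotes the mean of $e^{i\theta}$ on $I$, it follows that
$$
\|e^{i\theta}-m_I\|_{L^2(I)}\lesssim\eps\log\lambda .
$$
Hence the means over nested intervals of lengths comparable to $\lambda$ differ by $O(\eps\lambda^{-1/2}\log\lambda)$. These bounds are summable over dyadic $\lambda$. The means over successively doubled intervals therefore converge to a number $e^{i\theta_\infty}$ of modulus one. The limit does not depend on the initial interval, and $|m_I-e^{i\theta_\infty}|\lesssim\eps\lambda^{-1/2}\log\lambda$. This gives the first bound in \eqref{phase}. The second follows by taking $\lambda=2$ and using $|\theta'|\lesssim\eps$.
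\end{proof}

\begin{lemma}\label{lem-two}
Let $\psi,\tilde\psi$ satisfy the assumptions of Proposition \ref{prop-curve}, and let $\psi-\tilde\psi\in L^2(\R^3)$. Then $e^{i\theta_\infty}=e^{i\tilde\theta_\infty}$. If $\|\psi-\tilde\psi\|_{L^2}\le\eps$, then $\|\gamma-\tilde\gamma\|_{L^\infty}\lesssim\eps$.
\end{lemma}

\begin{proof}
Let $b_k$ be the integral over $(k,k+1)$ of $d^2+\tilde d^2+E_2(\tilde\psi^z)+\|\psi^z-\tilde\psi^z\|_{L^2}^2$. Choose a height in $(k,k+1)$ at which this function is at most $b_k$. If $b_k\lesssim M$, then \eqref{comparison} and Lemma \ref{lem-parameters}(b) give $|\gamma-\tilde\gamma|+|e^{i\theta}-e^{i\tilde\theta}|\lesssim\sqrt{b_k}$ at that height.

Now $b_k\to0$ as $|k|\to\infty$, and $\theta',\tilde\theta'\in L^2$. So $e^{i\theta}-e^{i\tilde\theta}\to0$ at infinity, and \eqref{phase} gives the first claim. In the second case $b_k\lesssim\eps^2$ for all $k$, and we conclude by the Lipschitz bounds in \eqref{curve}.
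\end{proof}

\subsection{Proof of Theorem \ref{th-stability}}

Existence, uniqueness and conservation of $E$ are proved in Appendix \ref{app}. We apply Proposition \ref{prop-curve} to $\psi(t)$ for each $t$. Since $\psi(t)-\psi_0\in L^2$, Lemma \ref{lem-two} shows that $e^{i\theta_\infty}$ does not depend on $t$. This proves \eqref{main-bound} and \eqref{main-sup}. By Lemma \ref{lem-parameters}(a),
$$
\delta_{\gamma(t,z_0),\theta_\infty}(\psi(t)^z)\le C_{M,R}\,(d(z)+\eps),\qquad|z-z_0|<R .
$$
Together with the bound on $\partial_z\psi$, this yields \eqref{main-local}. \qed

\section{Motion of the filament}\label{sec-4}

\subsection{Momentum estimates}

Fix a unit vector $\nu\in\R^2$. Put $\xi(x)=(\nu\cdot x)\chi_\lambda(x)$ and $Y=\nabla^\perp\xi=(-\partial_2\xi,\partial_1\xi)$. This planar field is bounded and divergence-free. It equals $\nu^\perp$ on $B_\lambda$, and $|\nabla Y|\lesssim\lambda^{-1}$. For $\zeta\in C_c^\infty(\R)$ put $\zeta_\lambda(z)=\zeta(z/\lambda)$ and define
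\begin{align*}
P(\zeta)&=\int_{\R^3}\zeta_\lambda\,\langle i\psi,Y\cdot\nabla_x\psi\rangle,\qquad
S(\zeta)=\int_{\R^3}\zeta_\lambda\,\langle\partial_z\psi,Y\cdot\nabla_x\psi\rangle,\\
J(\zeta)&=\int_{\R^3}\zeta_\lambda\sum_{j,k=1}^2\langle\partial_j\psi,\partial_k\psi\rangle\,\partial_jY_k .
\end{align*}
Along the solutions of Theorem \ref{th-stability},
\begin{equation}\label{momentum}
\frac{d}{dt}P(\zeta)=2J(\zeta)+2\lambda^{-1}S(\zeta').
\end{equation}
For smooth $\psi$, the left side equals $-2\int\zeta_\lambda\langle\cN(\psi),Y\cdot\nabla_x\psi\rangle$. The potential term drops out because ${\rm div}\,Y=0$, and an integration by parts gives \eqref{momentum}. The general case follows by mollification in space, since $\psi$ and $(1-|\psi|^2)\psi$ are continuous in time with values in $H^1_{\rm loc}$ and $L^2_{\rm loc}$ respectively.

\begin{lemma}\label{lem-momentum}
Let $\psi$ and $\gamma$ be as in Proposition \ref{prop-curve}. If $\lambda\ge\lambda_0(M)$ and $|\gamma|\le\eps\lambda^{2/3}$ on the support of $\zeta_\lambda$, then
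\begin{align}
P(\zeta)&=-2\pi\int\zeta_\lambda\,\nu\cdot\gamma\,dz+O(\eps\lambda\log\lambda),\label{est-P}\\
J(\zeta)&=O(\eps\lambda^{-1/2}),\qquad S(\zeta)=O\big(\eps(\lambda\log\lambda)^{1/2}\big),\label{est-J}\\
S(\zeta)&=-\pi\log\lambda\int\zeta_\lambda\,\nu^\perp\cdot\gamma'\,dz+O(\eps\lambda^{1/2}).\label{est-S}
\end{align}
\end{lemma}

\begin{proof}
Take $\lambda_0$ so large that $|\gamma|\le\lambda/2$ on $I={\rm supp}\,\zeta_\lambda$. On each slice we use \eqref{decomposition}, with $\Psi=V+u^z$ and $\hat Y=Y(\cdot+\gamma(z))$. The field $\hat Y$ equals $\nu^\perp$ on $B_{\lambda/2}$ and vanishes outside $B_{3\lambda}$. Put $\Omega=B_{3\lambda}\setminus B_{\lambda/2}$. We repeatedly use $\int_Id\,dz\lesssim\eps\lambda^{1/2}$ and $\eps^2\lesssim\eps$.

\emph{Estimate of $P$.} The contribution of $V$ to a slice is
$$
\int\hat Y\cdot A=-\int\big[\xi(x+\gamma)-\xi(x)\big]{\rm curl}\,A\,dx=-2\pi\,\nu\cdot\gamma+O(|\gamma|\lambda^{-2}).
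$$
Here we used that $\xi$ is odd, and that the bracket equals $\nu\cdot\gamma$ on $B_{\lambda/2}$ and is $O(|\gamma|)$ everywhere. After one integration by parts, the remaining contribution is
$$
\int\hat Y\cdot\big[2\langle iu,\nabla V\rangle+\langle iu,\nabla u\rangle\big]=\int\hat Y\cdot\big[2\langle iu,\nabla_AV\rangle+A\eta+\langle iu,\nabla_Au\rangle\big].
$$
By \eqref{hardy}, it is $O(d\sqrt{\log\lambda}+d^2\lambda\log\lambda)$. Integration over $I$ gives \eqref{est-P}.

\emph{Estimate of $J$.} The contribution of $V$ vanishes on each slice, because $\cN(V)=0$ and ${\rm div}\,\hat Y=0$. With $D_j=\partial_j-iA_j$,
$$
\langle\partial_j\Psi,\partial_k\Psi\rangle=\langle D_j\Psi,D_k\Psi\rangle+A_j\langle i\Psi,D_k\Psi\rangle+A_k\langle i\Psi,D_j\Psi\rangle+A_jA_k|\Psi|^2 .
$$
Since $|\Psi|\le1+|\eta|$, on $\Omega$ this differs from $\langle\partial_jV,\partial_kV\rangle$ by at most a constant times
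$$
|\nabla_Au|^2+\lambda^{-1}(1+|\eta|)|\nabla_Au|+\lambda^{-4}|u|+\lambda^{-2}|\eta| .
$$
The integral of this expression over $\Omega$ is $O(d+d^2)$. As $\nabla\hat Y$ is $O(\lambda^{-1})$ and supported in $\bar\Omega$, the bound on $J$ follows.

\emph{Estimate of $S$.} Multiplying $\psi$ by a constant, we may assume $\theta_\infty=0$. Put
$$
p(x,z)=(\partial_z\psi)(x+\gamma(z),z),\qquad h=e^{i\theta}u+(e^{i\theta}-1)V,\qquad Z=\chi_\lambda\,\nu^\perp\cdot\nabla V .
$$
Thus $\psi(x+\gamma(z),z)=V+h$. We have $\|p\|_{L^2}\lesssim\eps$ and $\|Z\|^2_{L^2(\R^2)}\lesssim\log\lambda$. By \eqref{hardy} and \eqref{phase},
$$
\|\nabla_xh\|_{L^2(B_{3\lambda}\times I)}\lesssim\eps\log^2\lambda .
$$
The function $\hat Y\cdot\nabla V-Z$ is $O(\lambda^{-1})$ and supported in $\bar\Omega$, so it is bounded in $L^2(\R^2)$. Therefore
\begin{equation}\label{S-reduced}
S(\zeta)=\int\zeta_\lambda\int\langle p,Z\rangle\,dx\,dz+O(\eps\lambda^{1/2}).
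\end{equation}
The Cauchy--Schwarz inequality now gives the second bound in \eqref{est-J}.

Next we insert $p=\partial_zh-\gamma'\cdot\nabla V-\gamma'\cdot\nabla_xh$ into \eqref{S-reduced}. The last term contributes $O(\eps^2\log^{5/2}\lambda)$. The middle term gives the right side of \eqref{est-S}, because
$$
\int\chi_\lambda\langle\partial_jV,\partial_kV\rangle\,dx=(\pi\log\lambda+O(1))\,\delta_{jk}.
$$
In the first term we integrate by parts in $z$. By parity $\int V\bar Z=0$, so this term is bounded by $C\lambda^{-1}\int_I|\int u\bar Z\,dx|\,dz$. For $r>1$, the function $Ze^{-i\vartheta}$ is $O(r^{-1})$ and has mean zero on each circle $S_r$. Poincar\'e's inequality on these circles and \eqref{equiv} give
$$
\Big|\int u\bar Z\,dx\Big|\lesssim\|u\|_{L^2(B_1)}+\int_{1<r<2\lambda}|\nabla(ue^{-i\vartheta})|\,dx\lesssim\lambda\,d(z).
$$
The first term is therefore $O(\eps\lambda^{1/2})$, and \eqref{est-S} follows.
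\end{proof}

\subsection{Proof of Theorem \ref{th-drift}}

We write $h_\lambda=(\lambda/\log\lambda)^{1/2}$ and $T_\lambda=\lambda^2/\log\lambda$, and we increase $\lambda_0(M)$ as needed. Fix $\zeta_0\in C_c^\infty(-1,1)$ with $\int\zeta_0=1$.

\emph{Proof of {\rm(i)} for $t=t'$.} By \eqref{curve}, $|\gamma(z+y)-\gamma(z)|\lesssim\eps|y|^{1/2}$. So for large $\lambda$, Lemma \ref{lem-momentum} applies after the point $(\gamma(z),z)$ is translated to the origin. Comparing \eqref{est-J} with \eqref{est-S} for two independent vectors $\nu$, we obtain
\begin{equation}\label{slope}
\Big|\int\gamma'(z+y)\,\zeta(y/\lambda)\,dy\Big|\lesssim\eps h_\lambda
\end{equation}
for each fixed $\zeta\in C_c^\infty$, uniformly in $z$.

Let $\bar\gamma_\lambda(z)=\int\gamma(z+\lambda y)\zeta_0(y)\,dy$. Apply \eqref{slope} to $\zeta_0$ and to the compactly supported primitive of $\frac12\zeta_0(y/2)-\zeta_0(y)$. This gives
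$$
\lambda|\bar\gamma_\lambda'|+|\bar\gamma_{2\lambda}-\bar\gamma_\lambda|\lesssim\eps h_\lambda,\qquad\lambda\ge\lambda_0 .
$$
For $\lambda\le2\lambda_0$, the Lipschitz bound gives $|\gamma-\bar\gamma_\lambda|\lesssim\eps$. Summing over dyadic scales, we get $|\gamma-\bar\gamma_\lambda|\lesssim\eps h_\lambda$ for all $\lambda\ge\lambda_0$. The choice $\lambda=\max(\lambda_0,|z-z'|)$ proves \eqref{modulus} for $t=t'$.

\emph{Proof of {\rm(i)} for $z=z'$.} By translation, take $t'=0$, $z=0$ and $\gamma(0,0)=0$. Let $\lambda\ge\lambda_0$ and $0\le t\le T_\lambda$; negative times are treated in the same way. Suppose that
\begin{equation}\label{bootstrap}
|\gamma(s,0)|\le\tfrac12\eps\lambda^{2/3},\qquad0\le s\le t .
\end{equation}
Then Lemma \ref{lem-momentum} applies to $\zeta_0$ and $\zeta_0'$ at all these times. By \eqref{momentum} and \eqref{est-J}, the change of $P(\zeta_0)$ on $[0,t]$ is at most a constant times
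$$
T_\lambda\,\eps\,(\log\lambda/\lambda)^{1/2}=\eps\lambda h_\lambda .
$$
By \eqref{est-P}, $|\bar\gamma_\lambda(t,0)-\bar\gamma_\lambda(0,0)|\lesssim\eps h_\lambda$. Hence
\begin{equation}\label{improved}
|\gamma(t,0)|\le C\eps h_\lambda\le\tfrac14\eps\lambda^{2/3}.
\end{equation}

Divide $[0,T_\lambda]$ into finitely many intervals on each of which $\|\psi(s)-\psi(s')\|_{L^2}\le\eps$. By Lemma \ref{lem-two}, $\gamma(\cdot,0)$ varies by at most $C\eps\le\frac14\eps\lambda^{2/3}$ on each of them. By induction on the intervals, \eqref{bootstrap} and \eqref{improved} hold on all of $[0,T_\lambda]$. For a given $t$, choose the smallest $\lambda\ge\lambda_0$ with $T_\lambda\ge t$. Then $h_\lambda\lesssim\ell(t)^{1/4}$, which completes the proof of (i).

\emph{Proof of {\rm(ii)}.} Translate so that $\gamma_n(0,0)=0$, and take $\eps=\sqrt M$. By \eqref{modulus}, for each $s>0$,
$$
\limsup_{n\to\infty}\ \sup_{|t-t'|+|z-z'|\le s}|\Gamma_n(t,z)-\Gamma_n(t',z')|\lesssim s^{1/2}+s^{1/4}.
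$$
The Arzel\`a--Ascoli argument gives a subsequence which converges locally uniformly to a continuous $\Gamma$, with $|\Gamma(t,z)|\lesssim|z|^{1/2}+|t|^{1/4}$.

Fix $\zeta$ and $\nu$, and write $\lambda=\lambda_n$. Let $P_n(t)$ be the value of $P(\zeta)/(2\pi\lambda h_\lambda)$ for $\psi_n$ at time $T_\lambda t$. By \eqref{modulus}, Lemma \ref{lem-momentum} applies for bounded $t$ and large $n$. Together with \eqref{momentum} and an integration by parts in \eqref{est-S}, it gives
$$
P_n(t)=-\int\zeta\,\nu\cdot\Gamma_n\,dz+o(1),\qquad P_n'(t)=\int\zeta''\,\nu^\perp\cdot\Gamma_n\,dz+O\big((\log\lambda)^{-1/2}\big),
$$
locally uniformly in $t$. In the limit, $\partial_t\Gamma=\partial_z^2\Gamma^\perp=i\partial_z^2\Gamma$.

\emph{Proof of {\rm(iii)}.} Take $M=1$. Let $\Gamma_0(z)=e^{-iz^2/4}\beta(z)$, where $\beta\in C_c^\infty(1,2)$ is nonnegative and not identically zero. Then $\Gamma_0(0)=0$, whereas
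$$
|(e^{i\partial_z^2}\Gamma_0)(0)|=(4\pi)^{-1/2}\int\beta>0 .
$$
For a small absolute constant $c_0>0$ and large $\lambda$, define
$$
b(z)=c_0\eps h_\lambda\Gamma_0(z/\lambda),\qquad\psi_0(x,z)=V\big(x-\chi_\lambda(x)b(z)\big).
$$
Then $\psi_0\in V+C_c^\infty(\R^3)$ and
$$
\|\partial_z\psi_0\|_{L^2}^2\lesssim\log\lambda\int|b'|^2dz\lesssim c_0^2\eps^2 .
$$
The function $u=\psi_0^z(\cdot+b(z))-V$ vanishes for $r\le\lambda/2$. For $r\ge\lambda/2$ it satisfies
$$
|u|\lesssim|b|r^{-1},\qquad|\nabla u|\lesssim|b|r^{-2},\qquad\big||V+u|^2-|V|^2\big|\lesssim|b|r^{-3}.
$$
So $\delta_{b(z),0}(\psi_0^z)\lesssim|b(z)|/\lambda$, and Lemma \ref{lem-expansion} gives $\int E_2(\psi_0^z)\,dz\lesssim c_0^2\eps^2/\log\lambda$. Thus $E(\psi_0)\le\eps^2$ if $c_0$ is small.

Every unit interval contains a height at which $d(z)\lesssim\eps$. Lemma \ref{lem-parameters}(b) at such heights and the Lipschitz bounds give $\|\gamma(0,\cdot)-b\|_{L^\infty}\lesssim\eps$. Therefore, as $\lambda\to\infty$, every limit in (ii) satisfies $\Gamma(0,\cdot)=c_0\eps\Gamma_0$. Continuous solutions of polynomial growth of the free Schr\"odinger equation are determined by their data, by duality with Schwartz solutions. Hence $\Gamma=c_0\eps\,e^{it\partial_z^2}\Gamma_0$, and
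$$
h_\lambda^{-1}|\gamma(T_\lambda,0)-\gamma(0,0)|\to c_0\eps(4\pi)^{-1/2}\int\beta .
$$
Every large $T$ equals some $T_\lambda$, and then $h_\lambda\sim(2T/\log T)^{1/4}$. This proves (iii). \qed

\appendix

\section{Proof of the global well-posedness in $\cE$}\label{app}

Let $\psi_0\in\cE$. On each slice, $\|(|\psi_0^z|^2-1)_+\|_{L^2}\le D(\psi_0^z)$. Theorem \ref{th-planar} thus gives $(|\psi_0|-1)_+\in L^4(\R^3)$, that is, $\psi_0\in L^\infty+L^4$.

The energy $E$ is defined on $\psi_0+H^1(\R^3)$ with values in $[0,\infty]$. It is lower semicontinuous there by Fatou's lemma, because $H^1$ convergence implies $H^1(\R^2)$ convergence of almost all slices along a subsequence. So Lemma \ref{lem-regular} applies with $F=E$. It shows that $\psi_0+H^1\subset\cE$, and it provides $\Phi=\psi_0+w$ with $\cN(\Phi)=2w\in H^1$.

We next apply interior elliptic estimates on unit balls, with bounds independent of the ball. From $\Phi\in L^4$ we get $\Delta\Phi\in L^{4/3}$, so $\Phi\in W^{2,4/3}\subset L^{12}$. Then $\Delta\Phi\in L^4$, so $\Phi\in W^{2,4}$. Hence $\Phi\in W^{1,\infty}(\R^3)$.

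For $\psi=\Phi+v$, equation \eqref{GP} becomes
\begin{equation}\label{eq-v}
i\partial_tv+\Delta v+2w+G(v)=0,\qquad G(v)=(1-|\Phi|^2)v-\eta_v(\Phi+v),
\end{equation}
where $\eta_v=|\Phi+v|^2-|\Phi|^2$ and $v(0)=-w$. The parts $G_j$ of $G$ of degree $j$ have coefficients in $W^{1,\infty}$. Therefore
$$
\|G_1(v)\|_{H^1}\lesssim\|v\|_{H^1},\qquad\|G_2(v)\|_{W^{1,4/3}}\lesssim\|v\|_{H^1}^2,\qquad\|G_3(v)\|_{W^{1,4/3}}\lesssim\|v\|_{H^1}^2\|v\|_{W^{1,4}},
$$
with the corresponding multilinear bounds for differences. The pair $(8/3,4)$ is admissible, and H\"older's inequality in time gains at least a factor $T^{1/4}$ for $T\le1$. Strichartz estimates \cite[Chapters 2 and 4]{Caz} then make the Duhamel map a contraction on a ball of
$$
C([-T,T],H^1)\cap L^{8/3}((-T,T),W^{1,4}),
$$
where $T$ depends only on $\Phi$, $w$ and $\|v(0)\|_{H^1}$. The same estimates without derivatives give uniqueness in $C([-T,T],H^1)$.

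By \eqref{increment}, the Hamiltonian of \eqref{eq-v} is
$$
-2(w,v)+q_\Phi(v)=E(\Phi+v)-E(\Phi).
$$
To see that it is conserved, put $\Pi_k=(1-\Delta/k)^{-1}$. Replace $2w+G(v)$ by $\Pi_k(2w+G(\Pi_kv))$, and replace $v(0)$ by $\Pi_kv(0)$. The resulting solutions belong to $C([-T,T],H^2)$. They conserve the Hamiltonian in which $v$ is replaced by $\Pi_kv$ in the terms without derivatives. The operators $\Pi_k$ are uniformly bounded and converge strongly to the identity on the Sobolev spaces used above. So the fixed points converge to $v$, and conservation passes to the limit.

Conservation gives $\|\nabla v\|_{L^2}^2+\|\eta_v\|_{L^2}^2\le C(1+\|v\|_{L^2}^2)$, with $C$ depending on $\psi_0$. Finally,
$$
\Big|\frac12\frac d{dt}\|v\|_{L^2}^2\Big|=\Big|\int\langle2iw-i\eta_v\Phi,v\rangle\Big|\le C(1+\|v\|_{L^2}^2).
$$
By Gronwall's lemma, $\|v\|_{H^1}$ stays bounded on bounded time intervals, so the solution is global.

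\end{document}
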